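# Special lagrangian fibrations of Calabi-Yau orbifolds with holonomy SU(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct a projective Calabi-Yau orbifold, with Ricci-flat metrics of holonomy $SU(n)$, which is fibred by special lagrangians over the $n$-sphere. The fibration is defined on the whole space, singular fibres included, and the singularities of the orbifold are products of ordinary double points of surfaces. On a finite quotient we further show that the fibration survives every small deformation of the Kähler-Einstein structure within its Kähler class.

## §0. Introduction

The deformation theory of a single smooth special lagrangian is well understood. McLean [16] proved that it is unobstructed, and Goto [8] proved that the moduli space stays smooth when the Kähler-Einstein structure is also allowed to move. Strominger, Yau and Zaslow [19] predicted much more. Near a large complex structure limit, a moduli space of special lagrangian tori should be completed by singular members so as to fibre the whole Calabi-Yau space.

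Such fibrations are known on flat tori, on hyperkähler manifolds, and on products and finite quotients of these. On Borcea-Voisin threefolds, Gross and Wilson [9] obtained fibrations for a degenerate metric, and Goldstein [7] for a Kähler metric which is not Ricci-flat. For Ricci-flat metrics the strongest general result is due to Li [15] and Blum-Liu [3], following Zhang [21]. In every polarized maximal degeneration there is a fibration on an open set of nearly full measure. This set contains no singular fibres, and Joyce [14] explained why these should be unstable. We know of no published example, smooth or orbifold, of a global fibration for a compact Ricci-flat metric with restricted holonomy $SU(n)$, $n\ge3$. In this paper we give orbifold examples in every dimension.

We first fix our terms. As in [8], a *Kähler-Einstein structure* is a pair $\Phi=(\Omega,\omega)$ of closed forms which is isomorphic at each point to the standard pair on $\mathbb C^n$. A real $n$-dimensional submanifold is *special lagrangian* if $\omega$ and $\operatorname{Im}\Omega$ vanish on it [11]. A *special lagrangian fibration* of a compact orbifold is a continuous surjection onto a manifold $B$ with two properties. In orbifold charts every fibre is locally a finite union of smooth special lagrangians, and over a dense open set $B_0$ the map is a smooth $T^n$-bundle.

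**Theorem A.** *For every $n\ge3$ there is a compact orbifold $Z$ of real dimension $2n$, with Kähler-Einstein structures $(\Omega_R,\omega_R)$ for all large real $R$, such that:*

1. *$Z$ is projective and locally isomorphic to $(\mathbb C^2/\pm1)^k\times\mathbb C^{n-2k}$. Its smooth locus is simply connected, and the metric $g_R$ has holonomy $SU(n)$.*
2. *There is a special lagrangian fibration $Z\to S^n$. The discriminant $S^n\setminus B_0$ is a union of submanifolds of codimension two with normal crossings.*
3. *The class $[\omega_R]/R$ is independent of $R$. As $R\to\infty$, the fibres of $(Z,R^{-2}g_R)$ shrink to points, and this space converges in the Gromov-Hausdorff sense to a flat orbifold metric on the base $S^n$.*

By (1), no finite cover of $Z$ splits as a product. We obtain $Z$ as a finite cover of an orbifold $X$ whose singularities are products of $D_4$ points. On $X$ the whole fibration deforms with the ambient structure, as a single special lagrangian does in [8].

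**Theorem B.** *Let $R$ be large. Every Kähler-Einstein structure on $X$ which is sufficiently close to $(\Omega_R,\omega_R)$ and has the same Kähler class admits a special lagrangian fibration over $S^n$, after a constant change of the phase of $\Omega$. These fibrations are all topologically conjugate. Each fibre is homeomorphic to $(S^2)^k\times T^{n-2k}$ for some $k$.*

The results have two limitations. We prove nothing about resolutions or smoothings of $Z$, so the conjecture for smooth manifolds is not settled here. Also, our family is a large complex structure limit in the metric sense of (3), which is that of [10]; we do not identify it with an algebraic degeneration.

The main difficulty is that the branches of a singular fibre move independently when the metric changes. We avoid this by placing the singularities of the fibres at $D_4$ points, where the local group permutes the branches transitively. The singular fibres are then smooth as orbifolds and can be deformed. It remains to deform the nearby tori, which have several necks of unrelated sizes, and to prove that they stay disjoint. For this we need a pointwise estimate of harmonic one-forms which is uniform in all the necks.

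Several ingredients are adapted from earlier work. Our four-dimensional building block is an orbifold version of an ALG space of Hein [12]. Such spaces were glued into collapsing K3 surfaces in [4], and our global construction is modelled on Joyce's Kummer constructions [13]. We correct the glued structure by working with closed forms, in the manner of [8]. Proving Schauder estimates by scaling is an idea of Simon [18]. Englebert [6] studied the stability of Cayley fibrations with isolated conical singularities, also through a lower bound on infinitesimal deformations.

In section 1 we describe the local models and state two theorems on their fibres, which are proved in section 2. In section 3 we construct $X$ and its Kähler-Einstein structures. In section 4 we assemble the fibres and prove Theorems A and B.

## §1. Deformations of special lagrangian fibres

Let $Y\subset\mathbb C\times\mathbb P^2$ be the fibrewise closure of the surface $\beta^2=\alpha(t^2-\alpha^2)$, and let $\Sigma_t$ be its fibre over $t\in\mathbb C$. The formulas
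$$t=v_1^4+v_2^4,\qquad \alpha=2v_1^2v_2^2,\qquad \beta=\sqrt2\,v_1v_2(v_1^4-v_2^4)$$
identify the affine part of $Y$ with $\mathbb C^2/Q$, where $Q\subset SU(2)$ is the quaternion group. The origin $o$ is the only singular point. The curve $\Sigma_0$ lifts to four distinct lines, which $Q$ permutes transitively with stabilizer $\pm1$. Hence $\Sigma_0$ is an orbifold sphere with one cone point of order two, which we call its *tip*.

Put $E=\mathbb C/(\mathbb Z+i\mathbb Z)$, with coordinate $w$. The Weierstrass functions give
$$Y\setminus\Sigma_0=(\mathbb C^*\times E)/\pm1,\qquad t=z^2 .$$
The form $\sigma=dw\wedge dz$ is a constant multiple of $dv_1\wedge dv_2$, and is a holomorphic symplectic form on $Y$. The map $(z,w)\mapsto(\bar z,\bar w)$ extends to $Y$; we call it *conjugation*. Put $\kappa_0=\frac i2(dw\wedge d\bar w+dz\wedge d\bar z)$.

**Proposition 1-1.** *There is an orbifold Kähler form $\kappa$ on $Y$, reversed by conjugation, such that $\kappa^2=\frac12\sigma\wedge\bar\sigma$ and all derivatives of $\kappa-\kappa_0$ are $O(e^{-c|z|})$ at infinity. Its metric is not flat.*

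*Proof.* All choices below are made compatibly with conjugation.

Scale the Fubini-Study form of $\mathbb P^2$ so that the fibres have area one. On $Y\setminus\Sigma_0$ it equals $\frac i2dw\wedge d\bar w+i\partial\bar\partial h$. Here $h$ is smooth, being a multiple of $\log(1+|\alpha|^2+|\beta|^2)$ plus a Green function of $E$. Cut $h$ off between $|z|=1$ and $|z|=2$. The resulting form is still positive on the fibres. Add a positive form from the base which is large on $|z|\le2$ and equals $\frac i2dz\wedge d\bar z$ near infinity. Finally add a small multiple of $i\partial\bar\partial(\chi|v|^2)$, where $\chi$ is a cut-off function at $o$. We obtain an orbifold Kähler form $\kappa_1$ which equals $\kappa_0$ outside a compact set. By changing the form from the base on a large annulus, we arrange that $\int_Y(\kappa_1^2-\kappa_0^2)=0$.

For large $\ell$, take $(\mathbb C/2\ell(\mathbb Z+i\mathbb Z)\times E)/\pm1$ and replace neighbourhoods of its four multiple fibres by copies of a domain in $(Y,\kappa_1)$. Yau's theorem [20], in its orbifold form [13, §6.5], gives $u_\ell$ with
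$$(\kappa_1+i\partial\bar\partial u_\ell)^2=\tfrac12\sigma\wedge\bar\sigma .$$
By uniqueness, $u_\ell$ is invariant under conjugation and under the translations which permute the four copies. Let $A\subset Y$ be a compact connected domain containing the support of $\kappa_1^2-\kappa_0^2$, and normalize $\int_Au_\ell=0$. The usual integration by parts gives
$$(p-1)\int|u_\ell|^{p-2}|\nabla u_\ell|^2\le C\int_A|u_\ell|^{p-1}\qquad(p\ge2).$$
The case $p=2$ and the Poincaré inequality on $A$ bound $\|\nabla u_\ell\|_{L^2}$. Moser iteration on $A$ then bounds $\sup_A|u_\ell|$, and the maximum principle bounds $u_\ell$ everywhere. Yau's higher estimates are therefore uniform in $\ell$. A subsequence converges to a solution $u$ on $Y$, with all derivatives bounded and $\nabla u\in L^2$. Put $\kappa=\kappa_1+i\partial\bar\partial u$. All derivatives of $u$ tend to zero at infinity.

On the double cover of the end, a first derivative $v$ of $u$ along $E$ is $\kappa$-harmonic and has mean zero on each fibre. Put $m(s)=\sup_{|z|\ge s}|v|$. There is $s_0$ such that $m(s+s_0)\le m(s)/2$ for $s\ge s_0$. Otherwise normalized translates of $v$ would converge to a nonzero bounded harmonic function on $\mathbb C\times E$ with mean zero on each fibre, which is impossible. Hence $v$ and its derivatives decay exponentially. The Monge-Ampère equation then gives the same decay for $u_{z\bar z}$.

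Finally, $\Sigma_0$ is minimal and has positive orbifold Euler characteristic. By the Gauss equation, $Y$ is not flat. ∎

The forms
$$\omega_Y=\operatorname{Re}\sigma,\qquad\Omega_Y=\kappa-i\operatorname{Im}\sigma$$
are a Kähler-Einstein structure for which every $\Sigma_t$ is special lagrangian. If we replace $\kappa$ by $\kappa_0$ and put $w=s_1+is_2$, $z=y_1-iy_2$, we get the flat structure with complex coordinates $s_j+iy_j$.

Our local model is $Y^k\times T^{n-2k}\times\mathbb R^{n-2k}$, where $n\geq 3$, with its product structure $(\Omega^0,\omega)$. Its fibres are
$$\Sigma_b=\Sigma_{t_1}\times\dots\times\Sigma_{t_k}\times T^{n-2k}\times\{y\},\qquad b=(t_1,\dots,t_k,y).$$
The $t_j$ are arbitrary and may vanish. Choose a function $\rho\le1$ on $Y$ which equals $|v|$ near $o$, is smooth and positive elsewhere, and equals $1$ outside a compact set. Put $r(t)=\min_{\Sigma_t}\rho$, so that $r=|t|^{1/4}$ for small $t$. We write $\rho_j,r_j,\nabla_j$ for these functions and the gradient on the $j$-th factor. The torus has index $j=0$, and $\rho_0=1$.

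Fix a conjugation invariant $\omega_Y$-compatible metric on $Y$ which is Euclidean near $o$ and is the metric of $\kappa_0$ near infinity. Take its normal exponential map along $\Sigma_t$ and correct it by Moser's method, using the radial homotopy formula. This gives a local symplectomorphism
$$W_t:\{\xi\in T^*_x\Sigma_t:|\xi|\le c\rho(x)\}\longrightarrow Y .$$
The construction is local, depends smoothly on $t$ away from $o$, and commutes with dilations near $o$. Near the tip $W_0$ is linear, and we use it on a full neighbourhood of the zero section. For large $|t|$, $W_t$ is the flat identification.

Let $W$ be the product of these maps with the flat one. The *graph* of a function $u$ on $\Sigma_b$ is the lagrangian immersion $F_u=W\circ du$. We measure its size by
$$M(u)=|\nabla^2u|+\sum_{j=0}^k\rho_j^{-1}|\nabla_ju| .$$

Now let $(\Omega,\omega)$ be a Kähler-Einstein structure on the unit neighbourhood of $\Sigma_b$, with the same $\omega$, such that
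$$\|\Omega-\Omega^0\|_{C^3}\le\delta,\qquad\int_{\Sigma_b}\operatorname{Im}\Omega=0. \tag{1-1}$$
We shall prove the following theorems in section 2. Their constants depend only on $n$, and not on $b$.

**Theorem 1-2.** *There are $\delta_0,\varepsilon_0,C>0$ with the following property. If $\delta\le\delta_0$, there is a smooth function $u$ on $\Sigma_b$ with $M(u)\le C\delta<\varepsilon_0$ whose graph is special lagrangian for $(\Omega,\omega)$. Up to a constant, $u$ is the only $C^{1,1}$ function with $M(u)\le\varepsilon_0$ and $F_u^*\operatorname{Im}\Omega=0$ almost everywhere.*

**Theorem 1-3.** *Let $\eta$ be a harmonic one-form on $\Sigma_b$ for the product metric. Let $\gamma$ be the cohomologous form which is harmonic for the metric induced by $F_u$ from $(\Omega,\omega)$. Then at every point*
$$|\gamma-\eta|\le C\delta\,|\eta| .$$
*In particular, if $\delta_0$ is small and $\eta\ne0$, then $\gamma$ has no zeros.*

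## §2. Proof of theorems

We write $\Sigma=\Sigma_b$. The notation $A\lesssim B$ means $A\le CB$ with $C$ depending only on $n$.

Fix a small $\rho_*$ and a large $K$. We use three kinds of *standard coordinates* $\zeta$ on $\Sigma_t$.

- On $\{\rho\ge\rho_*/2\}$ we use an atlas of uniformly bounded geometry. If $r$ is not small, we use such an atlas everywhere.
- On $\{Kr<\rho<\rho_*\}$ we use the *outer coordinate*, given by projection to one of the four lines. It is defined on a double cover of this region. The curve is the graph of a function of order $r^4|\zeta|^{-3}$.
- On the *core* $\{\rho\le2Kr\}$ we use a fixed atlas of $\{v_1^4+v_2^4=1\}$, dilated by $t^{1/4}$.

Put $\mu_q=1+r^4\rho^{-4-q}$. Recall that $W_t$ is homogeneous and smooth in $t$, and that $W_0$ is linear near the tip. Hence, in standard coordinates, the $q$-th derivatives of the metric coefficients and of $dW_t$ are $O(\mu_q)$. Moreover
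$$\mu_0\lesssim1,\qquad\rho\mu_{q+1}\lesssim\mu_q,\qquad\mu_q\mu_{q'}\lesssim\mu_{q+q'}. \tag{2-1}$$
We write $\mu_{j,q}$ for this function on the $j$-th factor, and put $\mu_{0,q}=1$.

We shall use three weights $D^p$ on $\Sigma$:

- (I) $D=1$ and $p=0$;
- (II) $D=\min(1,d_0+\operatorname{dist}(\cdot,x_0))$ and $p=n-\frac12$, where $d_0>0$ and $x_0\in\Sigma$;
- (III) $D=\rho_j$ and $p=4$, where $r_j>0$.

Fix a small $c>0$. For $x\in\Sigma$ and $0<d\le cD(x)$, the *box* at $(x,d)$ is a product of coordinate domains. In the torus we take the ball of radius $d$ about $x$. In the $j$-th factor we take

- (a) the disc of radius $d$ about $x_j$, if $d\le c\rho_j(x)$;
- (b) the annulus $Kr_j<|\zeta|<d$ in the outer coordinate, if $d\ge\rho_j(x)/c$.

If some factor satisfies neither condition, there is no box at $(x,d)$. For a tensor $f$, let $\operatorname{osc}(f;x,d)$ be the root mean square distance of its components from their means over the box. Put
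$$\varpi(x,d)=\Big(\frac d{D(x)}\Big)^{1/2}+\sum_{j=1}^k\min\Big(\frac d{\rho_j(x)},\frac{\rho_j(x)}d\Big)^{1/2}.$$
The sum of $\varpi(x,d)$ over dyadic $d\le D(x)$ is uniformly bounded. Define
$$\|f\|_D=\sup D^p|f|+\sup_{(x,d)}D(x)^p\,\frac{\operatorname{osc}(f;x,d)}{\varpi(x,d)},$$
$$M_D(u)=M(u)+D^{-1}|\nabla u|,\qquad \|u\|_{2,D}=\sup D^pM_D(u)+\|\nabla^2u\|_D .$$
We omit $D$ for the weight (I). We have $\|fg\|_D\lesssim\|f\|\,\|g\|_D$. The norm $\|u\|_{2,D}$ depends only on $du$, so it also makes sense for closed one-forms.

We call $f$ *tame of size $A$* on a box if $|f|\le A$ and $|\partial f|\le A(D^{-1}+\sum_j\mu_{j,1})$ there.

**Lemma 2-1.** *If $f$ is tame of size $A$ on the box at $(x,d)$, then $\operatorname{osc}(f;x,d)\lesssim A\varpi(x,d)$.*

*Proof.* Start at any point of the box. Move all coordinates of type (b) radially outwards at unit speed until each has modulus $d$. Then move to a fixed base point, keeping these moduli fixed. The change of $f$ is at most a multiple of
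$$A\Big(\frac d{D(x)}+\sum_{\rm(a)}\frac d{\rho_j(x)}+\sum_{\rm(b)}\frac{r_j^4}{|\zeta_j|^4}\Big).$$
The root mean square of $r_j^4/|\zeta_j|^4$ is $O(r_j/d)$, and $r_j\le\rho_j(x)$. ∎

By (2-1), the metric coefficients are tame of bounded size. The difference $\nabla^2u-\partial^2u$ is tame of size $\lesssim\sup M_D(u)$. Let $\Delta=\operatorname{div}\nabla$ be the Laplacian of the product metric.

**Proposition 2-2.** *For each of the three weights,*
$$\|u\|_{2,D}\lesssim\|\Delta u\|_D+\sup_xD(x)^{p-2}\sup_{x'\in B(x,cD(x))}|u(x')-u(x)| .$$

*Proof.* *Step 1.* We first show that
$$\|\nabla^2u\|_D\lesssim\|\Delta u\|_D+\sup D^pM_D(u). \tag{2-2}$$
Fix $x$, and let $N$ be the right side multiplied by $D(x)^{-p}$. A box is a product of discs and annuli, so it is uniformly quasi-convex. By Whitney's theorem, $u$ extends across the holes to a $C^{1,1}$ function $\tilde u$ with $|\partial^2\tilde u|\lesssim N$. The holes have relative volume $\lesssim\varpi^4$.

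Let $a^{il}$ be the mean of $g^{il}$ over the box. By Lemma 2-1, $a^{il}\partial_i\partial_l\tilde u$ is a constant plus an error with root mean square $\lesssim N\varpi(x,d)$. Campanato's estimate for constant coefficients gives, for small $\theta$,
$$\operatorname{osc}(\nabla^2u;x,\theta d)\le C\theta\operatorname{osc}(\nabla^2u;x,d)+C_\theta N\varpi(x,d),$$
provided that both boxes exist and have the same types. Fix $\theta$ with $C\theta\le\theta^{1/2}/2$, and note that $\varpi(x,\theta d)\ge\theta^{1/2}\varpi(x,d)$. If the box at $(x,d/\theta)$ is missing or has different types, then $\varpi(x,d)$ is bounded below and $\operatorname{osc}\lesssim N\varpi$ holds trivially. Iterating down from such a scale proves (2-2).

*Step 2.* Suppose that the proposition is false. Then there is a sequence of fibres, weights and functions with $\sup D^pM_D(u)=1$ for which the right side tends to zero. Choose $x$, with all $\rho_j(x)>0$, such that $D(x)^pM_D(u)(x)\ge\frac12$. Multiply $u$ by $D(x)^p$. We shall show that $M_D(u)(x)\to0$, which is a contradiction.

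Pass to a subsequence along which all ratios of the numbers $D(x),\rho_j(x),r_j$ converge in $[0,\infty]$. Put $\ell_0=D(x)$. Let $\ell_1\gg\dots\gg\ell_q$ represent the different orders of magnitude of those $\rho_j(x)$ which are $o(\ell_0)$. By (2-2), $\nabla^2u$ is uniformly Hölder continuous at scale $\ell_i$ wherever all $\rho_j\ge\epsilon\ell_i$. The rest of a ball of radius $\ell_i$ has relative volume $O(\epsilon^2)$. We claim:

$(*_i)$ The mean of $|\nabla^2u|^2$ over $B(x,A\ell_i)$ tends to zero. Here $A$ is small and fixed if $i=0$, and is any fixed number if $i\ge1$.

The oscillation of $u$ at scale $\ell_0$ is $o(\ell_0^2)$. Interpolation gives $(*_0)$, and also $|\nabla u(x)|=o(\ell_0)$.

Assume $(*_{i-1})$. Between the scales $A\ell_i$ and $\epsilon\ell_{i-1}$ the types of the boxes do not change, and the dyadic sum of $\varpi$ is $O(A^{-1/2}+\epsilon^{1/2})$. Compare the means of $\nabla^2u$ over successive boxes, and then let $\epsilon\to0$. This shows that the root mean square of $\nabla^2u$ over $B(x,A\ell_i)$ has upper limit $O(A^{-1/2})$.

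Rescale $\Sigma$ at $x$ by $\ell_i^{-1}$. The limit $P$ is a product of three kinds of factors:

- Euclidean spaces, from the torus and from the factors with $\rho_j(x)\gg\ell_i$;
- cones $\mathbb C/\pm1$;
- curves $\{v_1^4+v_2^4=\tau\}/Q$ with $\tau\ne0$.

Subtract from $u$ its first order Taylor polynomial in normal coordinates of the factors of the first kind. Since $|\nabla_ju|\lesssim\rho_j$ and the curvature is $O(\rho_j^{-2})$, this changes the Hessian by $o(1)$. After division by $\ell_i^2$, a subsequence converges to a $C^{1,1}$ harmonic function $\phi$ on $P$. The root mean square of $\nabla^2\phi$ over balls of radius $A$ tends to zero as $A\to\infty$. Since $\nabla^2\phi$ is also bounded, blowing down shows that $\phi=o(\operatorname{dist}^2)$.

The Laplacian $\Delta_j\phi$ along any one factor is again harmonic. The space $P$ lifts to a minimal submanifold of a Euclidean space, so the mean value inequality holds on it, and $\Delta_j\phi=0$. Each curve factor is conformally $E\setminus\{0\}$, with $|w|\approx|v|^{-2}$ near the puncture. A harmonic function on it which is $o(|w|^{-1})$ has at most a logarithmic singularity, and is constant because there is only one puncture. So $\phi$ depends only on the flat factors. It is affine by Liouville's theorem, and is independent of the cones because it is even. This proves $(*_i)$. Since $\nabla u$ is uniformly Lipschitz, it also proves that $|\nabla_ju(x)|=o(\rho_j(x))$ whenever $\rho_j(x)\approx\ell_i$.

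Finally, all $\rho_j(x)\gtrsim\ell_q$. So $(*_q)$ and Hölder continuity give $\nabla^2u(x)\to0$. Hence $M_D(u)(x)\to0$. ∎

**Proposition 2-3.** *For the weights* (I) *and* (II)*, we have $\|u\|_{2,D}\lesssim\|\Delta u\|_D$.*

*Proof.* For $t\ne0$, the surface $\Sigma_t$ is uniformly bi-Lipschitz to the connected sum of a unit sphere with a torus of size $r$. For $t=0$ it is bi-Lipschitz to the sphere. So balls in $\Sigma$ of radius $d\le1$ have volume $\approx d^n$ and satisfy a uniform Poincaré inequality, and $\Sigma$ has bounded diameter. These properties imply Gaussian heat kernel bounds [17]. Hence the Green function is $O(\operatorname{dist}^{2-n})$.

In case (II) we have $2<p<n$, so that
$$\int\operatorname{dist}(x,x')^{2-n}D(x')^{-p}dx'\lesssim D(x)^{2-p}.$$
This is also true in case (I). Thus $u$ differs from its mean by $O(D^{2-p}\|\Delta u\|_D)$, and Proposition 2-2 applies. ∎

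Define $\mathcal N(u)$ by $F_u^*\operatorname{Im}\Omega=\mathcal N(u)\,\mathrm{vol}$. For a closed one-form $\gamma$, let $V_\gamma$ be the derivative of $W$ at $du$ in the fibre direction $\gamma$. Put
$$\Theta_u(\gamma)=F_u^*(i_{V_\gamma}\operatorname{Im}\Omega),\qquad(\mathcal L_u\gamma)\,\mathrm{vol}=d\Theta_u(\gamma).$$
Then $\mathcal L_u\varphi:=\mathcal L_u(d\varphi)$ is the linearization of $\mathcal N$ at $u$. If $F_u$ is special lagrangian, $\Theta_u$ is the Hodge star of the induced metric [16]. In particular, for $\Omega=\Omega^0$ and $u=0$ we have $\Theta=*$ and $\mathcal L=\Delta$.

**Lemma 2-4.** *We have $\|\mathcal N(0)\|\lesssim\delta$. If $\|u\|_2$ is small, then for each weight*
$$\|(\mathcal L_u-\Delta)\varphi\|_D\lesssim(\delta+\|u\|_2)\,\|\varphi\|_{2,D}.$$
*The same holds with a closed one-form in place of $d\varphi$.*

*Proof.* In standard coordinates,
$$\mathcal N(u)=\sum_Ia_I(\zeta,\partial u)\,m_I(\partial^2u),$$
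where the $m_I$ are the minors of the Hessian. Let $a_I^0$ be the coefficients for $\Omega^0$. Consider a derivative of $a_I(\zeta,\xi)$ of total order at most three, having order $q_j$ in $(\zeta_j,\xi_j)$. It is $O(\prod_j\mu_{j,q_j})$, and the same derivative of $a_I-a_I^0$ is $O(\delta\prod_j\mu_{j,q_j})$.

By (2-1), contracting a $\xi_j$-derivative with $\partial_j\varphi$ lowers $q_j$ by one at the cost of a factor $M(\varphi)$. Put $\epsilon=\delta+\|u\|_2$. The following functions are therefore tame, with sizes bounded by multiples of the numbers shown:

- $a_I(\zeta,\partial u)-a_I^0(\zeta,0)$, size $\epsilon$;
- $\partial_\xi a_I(\zeta,\partial u)\cdot\partial\varphi$, size $\sup M_D(\varphi)$;
- $(\partial_\xi a_I(\zeta,\partial u)-\partial_\xi a_I^0(\zeta,0))\cdot\partial\varphi$, size $\epsilon\sup M_D(\varphi)$.

Differentiate the formula for $\mathcal N$, and apply Lemma 2-1 and the product inequality. ∎

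*Proof of Theorem 1-2.* By (1-1) and Stokes' theorem, $\mathcal N(u)$ has mean zero. Start with $u_0=0$ and solve
$$\Delta u_{i+1}=\Delta u_i-\mathcal N(u_i).$$
Each $u_i$ is smooth. By Proposition 2-3 and Lemma 2-4, the iteration is a contraction on a ball $\|u\|_2\le C\delta$. The limit is a $C^2$ solution of the elliptic equation $\mathcal N(u)=0$, and so it is smooth.

Let $u'$ be another solution as in the statement. Put $\phi=u'-u$ and $\bar\Theta=\int_0^1\Theta_{u+s\phi}\,ds$. Then $d\bar\Theta(d\phi)=0$ weakly, so $\int d\phi\wedge\bar\Theta(d\phi)=0$. The operator $\bar\Theta$ is pointwise within $O(\delta+\varepsilon_0)$ of $*$. Hence $d\phi=0$. ∎

From now on $u$ is this solution, and $\mathcal L=\mathcal L_u$. For the weights (I) and (II), Proposition 2-3 and Lemma 2-4 give
$$\|\varphi\|_{2,D}\lesssim\|\mathcal L\varphi\|_D. \tag{2-3}$$

The next lemma says that the flux through a small neck is controlled by second derivatives alone. Suppose that $r=r_j>0$ is small. Write $\Sigma=\Sigma_{t_j}\times\Sigma'$, and let $\mathcal C\subset\Sigma_{t_j}$ be the core.

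**Lemma 2-5.** *Let $\eta'$ be a closed one-form supported in the interior of $\mathcal C$, with $|\eta'|\lesssim r^{-3}$. Put*
$$\Lambda(\varphi)=\int\eta'\wedge\Theta_u(d\varphi),\qquad\Lambda_0(\varphi)=\int\eta'\wedge *d\varphi,\qquad I(\varphi)=\int_{\Sigma'}\sup_{\mathcal C\times\{x'\}}M(\varphi)\,dx' .$$
*Then $|\Lambda_0(\varphi)|\lesssim I(\varphi)$ and $|\Lambda(\varphi)-\Lambda_0(\varphi)|\lesssim\delta I(\varphi)$.*

*Proof.* The core has area $O(r^2)$, and $|\nabla_j\varphi|\lesssim rM(\varphi)$ on it. This gives the first inequality.

Write $W=(W_j,W')$ and $du=(d_ju,d'u)$, and fix $x_*\in\mathcal C$. For $(s,x_j,x')\in[0,1]\times\mathcal C\times\Sigma'$ put
$$P_u=\Big(s\,W_j\big(d_ju(x_j,x')\big),\ W'\big((1-s)\,d'u(x_*,x')+s\,d'u(x_j,x')\big)\Big).$$
The first entry uses the dilations of $\mathbb C^2/Q$. Define
$$J(u)=\int\eta'\wedge P_u^*\operatorname{Im}\Omega .$$
Both $\eta'$ and $\operatorname{Im}\Omega$ are closed. By Stokes' theorem, the derivative $DJ_u(\varphi)$ is a difference of terms at $s=1$ and $s=0$. The first is $\pm\Lambda(\varphi)$. The second vanishes, since it involves an $(n-1)$-form pulled back from the $(n-2)$-dimensional space $\Sigma'$. Likewise $\pm\Lambda_0(\varphi)$ is the derivative of $J$ at $u=0$ for $\Omega=\Omega^0$.

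The integrand of $J$ is a function of the following variables, which are linear in $u$:

- $\rho_i^{-1}\partial_iu$ and $\partial^2u$, at the points $(x_j,x')$ and $(x_*,x')$;
- $r^{-1}\big(d'u(x_j,x')-d'u(x_*,x')\big)$.

Since $\mathcal C$ has diameter $O(r)$, these variables are $O(\sup_{\mathcal C\times\{x'\}}M(u))$. By (2-1), the vector $r^{-1}\partial_sP_u$ and the derivatives of $P_u$ along $\mathcal C\times\Sigma'$ are functions of them with bounded $C^2$ norm. Thus the integrand is $r^{-2}$ times a function with bounded $C^2$ norm. Replacing $\Omega$ by $\Omega^0$ changes that function by $O(\delta)$ in $C^2$. As $M(u)\lesssim\delta$ and $\mathcal C$ has area $O(r^2)$, the second inequality follows. ∎

*Proof of Theorem 1-3.* The form $\eta$ is a sum of pointwise orthogonal harmonic forms from the factors, so we may assume that it comes from one factor. A factor $\Sigma_0$ has no such forms. Write $\gamma=\eta+d\psi$. Since $\mathcal L\gamma=0$ and $\operatorname{div}\eta=0$, we have
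$$\mathcal L\psi=-(\mathcal L-\operatorname{div})\eta. \tag{2-4}$$
If the factor is the torus, or if its $r_j$ is bounded below, we can normalize $|\eta|\approx1$. Then $\|\eta\|_2\lesssim1$, and Lemma 2-4 and (2-3) give $\|\psi\|_2\lesssim\delta$.

Suppose then that $r=r_j>0$ is small. On $\Sigma_{t_j}$ the form $dw$ is a constant multiple of $dv_1/v_2^3$. So we can normalize $|\eta|\approx\rho_j^{-3}$, and then $\|\eta\|_{2,\rho_j}\lesssim1$. Put $N=\|\psi\|_{2,\rho_j}$. Since $|d\psi|\le N\rho_j^{-3}$, it suffices to show that $N\lesssim\delta$. By (2-4), Lemma 2-4 and Proposition 2-2,
$$N\lesssim\delta+S,\qquad S=\sup_x\rho_j(x)^2\sup_{x'\in B(x,c\rho_j(x))}|\psi(x')-\psi(x)|. \tag{2-5}$$

We estimate $S$ by duality. Fix $x_0$, put $d=\rho_j(x_0)$, and use the weight (II) with $d_0=d$. Let $\chi$ be a cut-off function on $B(x_0,2cd)$ which equals $1$ on $B(x_0,cd)$. Put $g=\chi(\psi-\bar\psi)$, where the constant $\bar\psi$ is chosen so that $\int g=0$. Then $|g|+d|\nabla g|\lesssim Nd^{-2}$, so $\|g\|_D\lesssim Nd^{p-2}$. Solve $\mathcal L\varphi=g$ and $\Delta\varphi_0=g$. By (2-3) and Lemma 2-4,
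$$\|\varphi\|_{2,D}\lesssim Nd^{p-2},\qquad\|\varphi-\varphi_0\|_{2,D}\lesssim\delta Nd^{p-2}.$$

The set $\{\rho>Kr\}\subset\Sigma_{t_j}$ is a disc, on which $\eta$ has a primitive of order $\rho^{-2}$. Cutting this primitive off, we write $\eta=\eta'+dh$ with $\eta'$ as in Lemma 2-5. Since $\gamma$ is orthogonal to $d\varphi$ for the induced metric,
$$\int\psi g=-\int d\psi\wedge\Theta_u(d\varphi)=\int\eta\wedge\Theta_u(d\varphi)=\Lambda(\varphi)-\int hg .$$
For the product metric, the same computation gives $0=\Lambda_0(\varphi_0)-\int hg$. Subtract, and apply Lemma 2-5. As $p>n-2=\dim\Sigma'$, we obtain
$$\int\chi(\psi-\bar\psi)^2\lesssim\delta I(\varphi)+I(\varphi-\varphi_0)\lesssim\delta Nd^{p-2}\cdot d^{n-2-p}=\delta Nd^{n-4}.$$

So $d^2(\psi-\bar\psi)$ has mean square $\lesssim\delta N$ with respect to $\chi$, and Lipschitz constant $\lesssim N/d$. Balls of radius $s$ have volume $\approx s^n$, so these two bounds give $S^{n+2}\lesssim\delta N^{n+1}$. With (2-5) this yields $N\lesssim\delta$. ∎

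## §3-1. The orbifold X

Let $T=\mathbb C^n/(\mathbb Z^n+4Ri\,\mathbb Z^n)$, with coordinates $Z_j=s_j+iy_j$ and the flat Kähler-Einstein structure. For $1\le j\le n-1$, let $\iota_j$ be the involution
$$(Z_j,Z_{j+1})\longmapsto(-Z_j,\ 2Ri-Z_{j+1})$$
which fixes the other coordinates. These involutions commute and generate a group $\Gamma\cong(\mathbb Z/2)^{n-1}$. Projection to $y$ gives a map from $T/\Gamma$ to
$$B=(\mathbb R^n/4R\mathbb Z^n)/\Gamma .$$

The fixed set of $\iota_j$ in the base torus consists of the *axes* $y_j\in2R\mathbb Z$, $y_{j+1}\in R+2R\mathbb Z$. An element of $\Gamma$ involving both $\iota_j$ and $\iota_{j+1}$ translates $y_{j+1}$ by $2R$, so it has no fixed point. Hence the stabilizer of any point of the base torus is generated by involutions $\iota_j$ acting on disjoint pairs of coordinates. It follows that $B$ is a PL manifold, in which the images of the axes have codimension two and cross normally. Let $B_0$ be their complement.

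Near an axis of $\iota_j$ put $w=s_j+is_{j+1}$, and let $z$ be $y_j-iy_{j+1}$ measured from the axis. The tubes $|z|<R/3$ about the axes of $\iota_j$ and of $\iota_{j+1}$ are disjoint. Locally over $B$, the orbifold $T/\Gamma$ is a product of factors $(\mathbb C\times E)/\pm1$ and a flat factor. We replace each factor $(\mathbb C\times E)/\pm1$ by $Y$, which changes only its central fibre. The elements of $\Gamma$ identify these factors by the identity or by conjugation, so the replacements are consistent.

We obtain a compact orbifold $X$ with local groups $Q^k$ and a map $f:X\to B$. The symplectic form $\omega$ extends to $X$, and the fibres of $f$ are the $\Sigma_b$ of section 1.

In each factor $Y$, use a cut-off function of $|z|/R$ to interpolate between $\kappa$ on $|z|\le R/6$ and $\kappa_0$ on $|z|\ge R/4$. Rescale the result pointwise so that its square is $\frac12\sigma\wedge\bar\sigma$, and use it in place of $\kappa$ in $\Omega_Y$. Taking products, we obtain an $SU(n)$-structure $(\hat\Omega,\omega)$ on $X$. Its metric has bounded geometry, uniformly in $R$. Near each fibre it agrees with a local model of section 1 up to $O(\varepsilon)$ in every $C^l$ norm, where $\varepsilon=e^{-cR}$.

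**Lemma 3-1-1.** *Fix a large $R_0$. For $R\geq R_0$, the orbifolds for $R$ and $R_0$ can be identified so that their metrics are $CR$-bi-Lipschitz and the classes $[\omega]/R$ and $[\omega]/R_0$ agree.*

*Proof.* Choose an odd increasing diffeomorphism $h$ of $\mathbb R$ such that $h(y+R_0)=h(y)+R$, $h(y)=y$ for $|y|\le R_0/3$, and $1\le h'\le CR$. Apply $h$ to every $y_j$. This map is $\Gamma$-equivariant and preserves $(z,w)$ near the axes. So it extends to $X$ and is $CR$-bi-Lipschitz.

The two normalized symplectic forms differ by the exterior derivative of $\sum_j(h(y_j)/R-y_j/R_0)\,ds_j$. On a factor $Y$, near $\Sigma_0$, this one-form is a multiple of $\operatorname{Re}(z\,dw)$. It extends over $\Sigma_0$, because $z\,dw$ is, up to sign, the contraction of $\sigma$ with the holomorphic vector field $z\partial_z$ of $Y$. ∎

## §3-2. Kähler-Einstein structures

**Theorem 3-2-1.** *For large $R$ there is a Kähler-Einstein structure $(\Omega_R,\omega)$ on $X$ with $\|\Omega_R-\hat\Omega\|_{C^3}\le e^{-c'R}$, where $c'>0$.*

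In this subsection $\|\cdot\|_l$ is the $C^{l,1/2}$ norm and $l=10$. We write $A\preceq B$ if $A\le CR^CB$, with $C$ independent of $R$. Let $\Box$ be the Hodge Laplacian of $(\hat\Omega,\omega)$, let $G$ be its Green operator, and let $H$ be the harmonic projection.

**Lemma 3-2-2.** *$G$ gains two derivatives and has norm $\preceq1$. Let $P$ be a projection to a type, or the product with $\omega$. Then $[G,P]$ gains two derivatives, $[H,P]$ is smoothing, and both have norm $\preceq\varepsilon$.*

*Proof.* The first eigenvalue of $\Box$ on exact forms is the infimum of $\|d\alpha\|^2/\inf_{d\beta=0}\|\alpha+\beta\|^2$ over non-closed $\alpha$. This involves the metric only through $L^2$ norms, as observed by Dodziuk [5]. By Lemma 3-1-1, the positive spectrum of $\Box$ is bounded below by a power of $R^{-1}$. The volume is $O(R^n)$, so local Schauder estimates give the bound on $G$.

The operator $[\Box,P]$ has order two and coefficients $O(\varepsilon)$, since it vanishes for the local models. We have
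$$[G,P]=-G[\Box,P]G-H[P,\Box]G^2+G^2[\Box,P]H$$
and $H=1-\Box G$. The remaining claims follow. ∎

Let $\mathcal O\to X$ be the bundle of complex $n$-forms which form an $SU(n)$-structure together with $\omega$. Its fibres are orbits of $Sp(2n,\mathbb R)$. Its vertical tangent space at $\hat\Omega$ is the sum of $i\mathbb R\hat\Omega$ and the primitive $(n-1,1)$-forms. For an $n$-form $a$, let $a^\perp$ be the component normal to this space. For an $(n+1)$-form $\gamma$, let $\gamma^\perp$ be the component outside the types $(n,1)$ and $(n-1,2)$.

**Lemma 3-2-3.** *There is a real linear operator $\mathcal S$, defined on exact $(n+1)$-forms $\gamma$ with $\omega\wedge\gamma=0$, such that*
$$\|\mathcal S\gamma\|_{l+1}\preceq\|\gamma\|_l,\qquad\|d\mathcal S\gamma-\gamma\|_l+\|(\mathcal S\gamma)^\perp\|_{l+1}\preceq\varepsilon\|\gamma\|_l+\|\gamma^\perp\|_l .$$

*Proof.* Put $\alpha=2\bar\partial^*G\gamma$. Let $\beta$ be the $(n-1,0)$-form for which $\omega\wedge\beta$ is the $(n,1)$-part of $2\bar\partial^*G(\omega\wedge\alpha)$. Write the $(n,0)$-part of $\alpha-d\beta$ as $\phi\hat\Omega$. Let $m$ be the mean of $\operatorname{Re}\phi$, and solve $\frac12\operatorname{div}\nabla h=\operatorname{Re}\phi-m$. Define
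$$\mathcal S\gamma=\alpha-d\beta-d(i_{\nabla h}\hat\Omega)-m\hat\Omega .$$
The first estimate follows from Lemma 3-2-2.

Suppose for a moment that $\hat\Omega$ is closed and $\gamma^\perp=0$. The identity $2(d\bar\partial^*+\bar\partial^*d)=\Box$ gives $d\alpha=\gamma$, and $\alpha$ has types $(n,0)$ and $(n-1,1)$. The form $\omega\wedge\alpha$ is closed, has type $(n,2)$, and has no harmonic part. The same identity gives $d(\omega\wedge\beta)=\omega\wedge\alpha$, so $\alpha-d\beta$ is primitive. The form $d(i_{\nabla h}\hat\Omega)=L_{\nabla h}\hat\Omega$ is primitive, because $L_{\nabla h}\omega$ has type $(1,1)$. Its $(n,0)$-part is $\frac12(\operatorname{div}\nabla h)\hat\Omega$. Hence $d\mathcal S\gamma=\gamma$ and $(\mathcal S\gamma)^\perp=0$.

This argument uses only local identities of Kähler-Einstein structures and the commutation relations in Lemma 3-2-2. For $(\hat\Omega,\omega)$, each of them holds up to an operator of no higher order, with norm $\preceq\varepsilon$. The contribution of $\gamma^\perp$ is $\preceq\|\gamma^\perp\|_l$. This proves the second estimate. ∎

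*Proof of Theorem 3-2-1.* Let $\Pi$ be the nearest point projection to $\mathcal O$. Put
$$\Omega^{(0)}=\hat\Omega,\qquad\Omega^{(i+1)}=\Pi\big(\Omega^{(i)}-\mathcal S\,d\Omega^{(i)}\big).$$
Write $\tau_i=\|d\Omega^{(i)}\|_l$ and $e_i=\|\Omega^{(i)}-\hat\Omega\|_{l+1}$.

Since $\omega\wedge\Omega^{(i)}=0$, we have $\omega\wedge d\Omega^{(i)}=0$. For the almost complex structure of $\Omega^{(i)}$, the form $d\Omega^{(i)}$ has types $(n,1)$ and $(n-1,2)$. Hence $\|(d\Omega^{(i)})^\perp\|_l\preceq e_i\tau_i$. By Lemma 3-2-3, the component of $\mathcal S\,d\Omega^{(i)}$ normal to $\mathcal O$ at $\Omega^{(i)}$ is $\preceq(\varepsilon+e_i)\tau_i$. So $\Pi$ moves its argument by $\preceq(\varepsilon+e_i+\tau_i)\tau_i$ in $\|\cdot\|_{l+1}$. Therefore
$$\tau_{i+1}\preceq(\varepsilon+e_i+\tau_i)\tau_i,\qquad e_{i+1}-e_i\preceq\tau_i .$$
As $\tau_0\preceq\varepsilon$, induction gives $\tau_{i+1}\le\tau_i/2$ and $e_i\preceq\varepsilon$ for large $R$. The limit is a closed section of $\mathcal O$ of class $C^{l+1}$.

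Its almost complex structure is integrable [8, Lemma 3-1-2], and both forms are smooth in holomorphic charts by elliptic regularity. Approximate the identity map to this new smooth structure by a smooth diffeomorphism, and restore $\omega$ by Moser's method. This changes the form arbitrarily little in $C^3$ and makes it smooth in the original atlas. ∎

**Proposition 3-2-4.** *For large $R$, the restricted holonomy group of $(\Omega_R,\omega)$ is $SU(n)$, and $X$ is projective.*

*Proof.* Choose a smooth point of $Y$ at which the curvature is nonzero. There the curvature operator is a nonzero traceless symmetric endomorphism of $\mathfrak{su}(2)$. Its image has dimension at least two, and so generates $\mathfrak{su}(2)$.

Fix a base point of $X$ over $y=(R/2,\dots,R/2)$. For each $j$, join it to the chosen point in a factor $Y$ belonging to $\iota_j$. We do this by a path of length $O(R)$ which moves only the coordinates $Z_j$ and $Z_{j+1}$ and meets no other tube. Along this path $(\hat\Omega,\omega)$ is a product of a four-dimensional structure and a flat one. So the curvature, transported to the base point, takes its values in the subalgebra $\mathfrak{su}(2)_j$ acting on these two coordinates.

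For the metric of $\Omega_R$, the curvature and the transport differ from these by $o(1)$. The subalgebras $\mathfrak{su}(2)_j$ generate $\mathfrak{su}(n)$, and generating is an open condition. This proves the first claim.

By Bochner's argument $H^{2,0}(X)=0$. So $X$ has a rational Kähler class, and is projective by Baily's embedding theorem [2]. ∎

## §4. Special lagrangian fibrations and Kähler-Einstein structures

### §4-1

Let $R$ be large, and let $(\Omega,\omega)$ be any Kähler-Einstein structure on $X$ such that $\|\Omega-\hat\Omega\|_{C^3}$ is less than a small constant depending only on $n$. The integral of $\Omega$ over $\Sigma_b$ is independent of $b$ and is close to $1$. After a small constant change of phase, (1-1) holds for every fibre.

Theorem 1-2 gives a function $u_b$ on each $\Sigma_b$. The maps $W$ agree on the overlaps of the local models, so by uniqueness $du_b$ does not depend on the model used. Define
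$$\Psi:X\to X,\qquad\Psi(x)=F_{u_b}(x)\quad\text{for }b=f(x).$$
We stratify $B$ by the sets of indices $j$ for which $t_j=0$, and put $X_0=f^{-1}(B_0)$.

**Lemma 4-1-1.** *Over each stratum of $B$, the map $\Psi$ is a smooth immersion of orbifolds. In particular $\Psi|_{X_0}$ is a local diffeomorphism.*

*Proof.* Over a stratum, the $\Sigma_b$ form a smooth family of orbifolds. By (2-3), the implicit function theorem and uniqueness, $du_b$ is smooth in $b$. Each $F_{u_b}$ is an immersion.

Let $\dot b\ne0$ be tangent to the stratum. Contract $\omega$ with the variation fields of the two families $\Sigma_b$ and $F_{u_b}$. This gives one-forms $\eta$ and $\gamma$ on $\Sigma_b$, which are harmonic for the product metric and for the induced metric respectively [16]. We have $\eta\neq0$. The two forms are cohomologous, because the graphs are exact. By Theorem 1-3, $\gamma$ has no zeros. So the variation field of $F_{u_b}$ is nowhere tangent to the fibre. ∎

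**Lemma 4-1-2.** *$\Psi$ is continuous and homotopic to the identity.*

*Proof.* Let $b_i\to b$. Away from the tips of $\Sigma_b$, the fibres $\Sigma_{b_i}$ converge smoothly. Since $\|u_{b_i}\|_2\lesssim\delta$, a subsequence of the $u_{b_i}$ converges there in $C^2$, modulo constants. The limit solves the equation and satisfies $M\lesssim\delta$. So it extends across the tips as a $C^{1,1}$ function, and by uniqueness it is $u_b$.

The forms $du_{b_i}$ are uniformly Lipschitz, and $|\nabla_ju_{b_i}|\lesssim\delta\rho_j$. Hence the convergence of $F_{u_{b_i}}$ extends to the tips. The maps $F_{su_b}$, $0\le s\le1$, give the homotopy. ∎

**Theorem 4-1-3.** *$\Psi$ is a homeomorphism, and $\pi=f\circ\Psi^{-1}$ is a special lagrangian fibration for $(\Omega,\omega)$.*

*Proof.* By Lemma 4-1-2, $\Psi$ has degree one and is surjective. The set $A=\Psi(X\setminus X_0)$ is compact, and has Hausdorff dimension at most $2n-2$ by Lemma 4-1-1. It contains the singular locus of $X$, because $\Psi(X_0)$ consists of smooth points.

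Since $X_0$ is connected, the Jacobian of $\Psi$ has constant sign on it. By the degree formula, every point outside $A$ has exactly one preimage. So $\Psi$ maps $\Psi^{-1}(X\setminus A)$ homeomorphically onto $X\setminus A$. This set is dense in $X$, since $A$ has measure zero and $\Psi|_{X_0}$ is a local diffeomorphism.

Suppose that a point $q$ has more than one preimage. By Lemma 4-1-1 the compact set $\Psi^{-1}(q)$ is countable, and hence totally disconnected. So it is covered by two disjoint open sets $U_1$ and $U_2$, each of which meets it. Choose a connected neighbourhood $V$ of $q$ with $\Psi^{-1}(V)\subset U_1\cup U_2$. The set $V\setminus A$ is connected, as $A$ has codimension at least two. Hence $\Psi^{-1}(V\setminus A)$ is connected. It is dense in $\Psi^{-1}(V)$, so it meets both $U_1$ and $U_2$. This is a contradiction.

Thus $\Psi$ is a continuous bijection of a compact Hausdorff space, and so a homeomorphism. The fibres of $\pi$ are the special lagrangians $F_{u_b}(\Sigma_b)$. Over $B_0$, $\pi$ is a smooth torus bundle by Lemma 4-1-1. ∎

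### §4-2

**Proposition 4-2-1.** *$B$ is homeomorphic to $S^n$.*

*Proof.* The lifts of $\Gamma$ to $\mathbb R^n$ form a group generated by the rotations about the axes, since each lattice generator is a product of two parallel rotations. A group generated by elements with fixed points has a simply connected quotient [1]. So $B$ is a simply connected closed manifold.

Let $P=[0,2R]\times[0,R]^{n-2}\times[R,3R]$. Give the colour $j$ to the facets of $P$ on which $y_j\in2R\mathbb Z$, and to those on which $y_{j+1}\in R+2R\mathbb Z$. Then $B$ is obtained from $P\times(\mathbb Z/2)^{n-1}$ by gluing along the facets of colour $j$ with the $j$-th generator. For such a space Davis [22, Theorem 8.1.2] gives
$$H_*(B;\mathbb Z)=\bigoplus_{S\subset\{1,\dots,n-1\}}H_*(P,P^S;\mathbb Z),$$
where $P^S$ is the union of the facets with colours in $S$.

If $S$ is neither empty nor the whole set, there is $i$ with $2\le i\le n-1$ such that exactly one of $i-1$ and $i$ lies in $S$. Then $P^S$ contains exactly one of the two facets normal to $y_i$, and retracts onto it. So only the empty set and the whole set contribute, and $B$ is a homology sphere. The topological Poincaré conjecture completes the proof. ∎

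*Proof of Theorem B.* By Moser's method we may assume that the nearby structure has Kähler form $\omega$. The result then follows from Theorem 3-2-1, Theorem 4-1-3 and Proposition 4-2-1. Each of the fibrations is conjugate to $f$. ∎

**Proposition 4-2-2.** *The smooth locus $X_{\rm reg}$ has fundamental group $(\mathbb Z/2)^n$. The universal orbifold cover $Z$ of $X$ has local groups $\{\pm1\}^k$, and its smooth locus is simply connected.*

*Proof.* The section $s=0$ gives $\pi_1(X_0)=\mathbb Z^n\rtimes\pi_1(B_0)$. We obtain $\pi_1(X_{\rm reg})$ by killing the meridians of the components of codimension two in $X_{\rm reg}\setminus X_0$. The section meets the singular fibres transversely at smooth points, so these meridians can be taken in the section. They normally generate $\pi_1(B_0)$, because $B$ is simply connected. Hence $\pi_1(X_{\rm reg})$ is the group of coinvariants of $\mathbb Z^n$. Each coordinate changes sign under some $\iota_j$, so this group is $(\mathbb Z/2)^n$.

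Consider a local group $Q$ belonging to $\iota_j$. The curve $v_1^4+v_2^4=t$ is connected, so $Q$ is generated by loops in a nearby curve $\Sigma_t$. Its image in $(\mathbb Z/2)^n$ is therefore the subgroup of order four given by the coordinates $j$ and $j+1$. Its kernel is $\{\pm1\}$. The factors of $Q^k$ use disjoint pairs of coordinates, so the kernel on $Q^k$ is $\{\pm1\}^k$. In particular the smooth locus of $Z$ is the universal cover of $X_{\rm reg}$. ∎

*Proof of Theorem A.* Pull back $(\Omega_R,\omega)$ and $\pi$ to $Z$, with the phase chosen as in §4-1. Statement (1) follows from Propositions 3-2-4 and 4-2-2.

The fundamental group of a smooth fibre maps onto $(\mathbb Z/2)^n$, so its preimage in $Z$ is a connected torus. Thus (2) follows from Theorem 4-1-3 and Proposition 4-2-1.

The first claim of (3) is Lemma 3-1-1. The fibres have bounded diameter for $g_R$. Outside the tubes $|z|<\sqrt R$, the metric agrees with the flat one up to a factor $1+o(1)$. Inside them it is, up to the same factor, a product whose factors $Y$ have diameter $O(\sqrt R)$. Hence $(Z,R^{-2}g_R)$ converges to the flat orbifold $(\mathbb R^n/4\mathbb Z^n)/\Gamma$, which is the base. ∎

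## References

[1] M. A. Armstrong, The fundamental group of the orbit space of a discontinuous group, Proc. Cambridge Philos. Soc. 64 (1968), 299–301.

[2] W. L. Baily, On the imbedding of V-manifolds in projective space, Amer. J. Math. 79 (1957), 403–430.

[3] H. Blum and Y. Liu, Valuative independence for Calabi-Yau varieties, arXiv:2604.27890.

[4] G. Chen, J. Viaclovsky and R. Zhang, Collapsing Ricci-flat metrics on elliptic K3 surfaces, arXiv:1910.11321.

[5] J. Dodziuk, Eigenvalues of the Laplacian on forms, Proc. Amer. Math. Soc. 85 (1982), 437–443.

[6] G. Englebert, Conically singular Cayley submanifolds III: Fibrations, arXiv:2407.20415.

[7] E. Goldstein, Calibrated fibrations, arXiv:math/9911093.

[8] R. Goto, Moduli spaces of special Lagrangians and Kähler-Einstein structures, arXiv preprint, 2001.

[9] M. Gross and P. M. H. Wilson, Mirror symmetry via 3-tori for a class of Calabi-Yau threefolds, Math. Ann. 309 (1997), 505–531.

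[10] M. Gross and P. M. H. Wilson, Large complex structure limits of K3 surfaces, J. Differential Geom. 55 (2000), 475–546.

[11] R. Harvey and H. B. Lawson, Calibrated geometries, Acta Math. 148 (1982), 47–157.

[12] H.-J. Hein, Gravitational instantons from rational elliptic surfaces, J. Amer. Math. Soc. 25 (2012), 355–393.

[13] D. D. Joyce, Compact manifolds with special holonomy, Oxford University Press, 2000.

[14] D. D. Joyce, Singularities of special Lagrangian fibrations and the SYZ conjecture, arXiv:math/0011179.

[15] Y. Li, Valuative independence and metric SYZ conjecture, arXiv:2605.00516.

[16] R. McLean, Deformations of calibrated submanifolds, Comm. Anal. Geom. 6 (1998), 705–747.

[17] L. Saloff-Coste, Aspects of Sobolev-type inequalities, Cambridge University Press, 2002.

[18] L. Simon, Schauder estimates by scaling, Calc. Var. Partial Differential Equations 5 (1997), 391–407.

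[19] A. Strominger, S.-T. Yau and E. Zaslow, Mirror symmetry is T-duality, Nuclear Phys. B 479 (1996), 243–259.

[20] S.-T. Yau, On the Ricci curvature of a compact Kähler manifold and the complex Monge-Ampère equation I, Comm. Pure Appl. Math. 31 (1978), 339–411.

[21] Y. Zhang, Collapsing of Calabi-Yau manifolds and special Lagrangian submanifolds, Univ. Iagel. Acta Math. 54 (2017), 53–78.

[22] M. W. Davis, The geometry and topology of Coxeter groups, Princeton University Press, 2008.
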